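\documentclass{article}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\dsp}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\pf}{\noindent{\bf Proof}}
\newcommand{\ep}{\hfill$\blacksquare$\medskip}

\begin{document}
\title{KPZ Scaling of Driven Open Quantum Spin Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study translation invariant Lindblad evolutions of the infinite spin-$1/2$ chain that conserve the magnetization, satisfy local balance and irreducibility conditions, and carry a non-zero stationary current. The Hamiltonian is any finite range interaction with this conservation law. We prove that on the spatial scale $t^{2/3}$ the evolution of the density is asymptotic, in $L^2$ of the stationary state, to the totally asymmetric exclusion process. Hence the two-point function converges to the Pr\"ahofer--Spohn scaling function, and the Onsager coefficient at time $t$ is of exact order $t^{1/3}$. This establishes the superdiffusion conjectured by Ampelogiannis and Doyon for nearest neighbour chains, with its exponent and its scaling form. No integrability or smallness is assumed. The proof adds a weak reset to the dynamics and locates the configurations on which entropy is produced.
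\end{abstract}

\section{Introduction}

A one-dimensional system with a single conserved density is expected to be superdiffusive when its stationary current has non-zero curvature as a function of the density \cite{BKS}. Correlations should then spread like $t^{2/3}$, with the universal shape $f_{\rm KPZ}$ of the Kardar--Parisi--Zhang (KPZ) class \cite{PS}. For the totally asymmetric simple exclusion process (TASEP) this is a theorem \cite{FS,BFP,BS}, proved by exact formulas and monotone couplings.

The same prediction applies to open quantum spin chains whose environment moves spin preferentially in one direction. In the solvable quantum exclusion process \cite{RE}, the occupation numbers follow a classical exclusion process. Once the Hamiltonian contains a hopping term, they no longer form a Markov process, and neither tool is available. Ampelogiannis and Doyon \cite{AD} considered the general nearest neighbour Lindbladian with conserved magnetization and local detailed balance. They proved that its Onsager coefficient is strictly positive when the stationary current is non-zero. They conjectured that it is infinite, and left this open. KPZ behaviour of one such model, the XXZ chain with asymmetric incoherent hopping, is the subject of \cite{Liu}. We know of no earlier proof of superdiffusion in the presence of coherent hopping.

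For classical exclusion processes of finite range, superdiffusivity was proved in \cite{LQSY}. Quastel and Valk\'o \cite{QV} obtained the exponent $1/3$ in the sense of Laplace transforms, using Sethuraman's comparison of resolvents \cite{Set}. Quastel and Sarkar \cite{QS} introduced the plan of transferring the scaling limit itself from the TASEP by Duhamel's formula and a sector bound. They also related gradients of the TASEP semigroup to the position of an optimizer. We use these two ideas, but not their results.

\medskip

Here we prove the conjecture of \cite{AD}, and we identify the exponent and the scaling function, for a class of finite range Lindbladians that contains all the current carrying models of \cite{AD}. Both facts follow from a norm comparison with the TASEP, Theorem \ref{main}. In our setting a sector bound only shows that the difference of the two evolutions is at most of the order of the KPZ fluctuations. We have to show that it is of smaller order.

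Our argument for this has parallels with the treatment of quantum reset models by Haack and Joye \cite{HJ}. They write the steady state of a dynamics with reset as an exponential time average, and split the entropy production \cite{Sp} into non-negative contributions whose leading order is a sum of squares. They also use analyticity along affine families of generators. We split the entropy production bond by bond. The entropy produced at a bond by a density fluctuation is dominated by a non-increasing function of the surrounding configuration, for a suitable order. A source placed at that bond has a lasting effect only where the density of a certain reset steady state is not small. This density is non-decreasing, and it concentrates on a rare event as the reset rate goes to zero. The two sets of configurations are thus almost disjoint. It follows that a weak reset does not change the response to the quantum part of the generator. With a reset, that response is local and vanishes on the KPZ scale.

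\medskip

Section \ref{sec:res} states the hypotheses and the results. Section \ref{sec:ep} derives the entropy balance with resets. Section \ref{sec:ref} locates the entropy production of the TASEP, and Section \ref{sec:small} completes the proofs. Examples are given in Section \ref{sec:ex}.

\section{Driven spin chains in the Lindbladian setup}\label{sec:res}

Each site $x\in\Z$ carries a copy of $\mathbb C^2$, with $a_x=|0\rangle\langle 1|$ and $n_x=a_x^*a_x$. We call up spins particles. Let $I=\{0,\dots,R\}$, $R\geq1$, and $N_I=\sum_{x\in I}n_x$. Let $h=h^*$ and finitely many $\Gamma_\alpha$ act on the sites of $I$, and let $h_x,\Gamma_{\alpha,x}$ be their images under the translation $\tau_x$. The generator in the Heisenberg picture is
\begin{equation}\label{gen}
L=\sum_{x\in\Z}L_x,\qquad L_xf=i[h_x,f]+\sum_\alpha\Big(\Gamma_{\alpha,x}^*f\,\Gamma_{\alpha,x}-\tfrac12\{\Gamma_{\alpha,x}^*\Gamma_{\alpha,x},f\}\Big).
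\end{equation}
We make three assumptions.

\medskip\noindent
{\bf Cons}: $h$ and all $\Gamma_\alpha$ commute with $N_I$.

\medskip\noindent
{\bf Bal}: $\sum_\alpha[\Gamma_\alpha,\Gamma_\alpha^*]=\sum_{y=0}^{R-1}c_y(n_{y+1}-n_y)$ for real numbers $c_y$ with $c:=\sum_yc_y\neq0$.

\medskip\noindent
{\bf Irr}: The unital $*$-algebra generated by the $\Gamma_{\alpha,x}$ contains $a_1^*a_0$.

\begin{rem}
For $R=1$, {\bf Cons} and {\bf Bal} describe the models of \cite{AD} with non-zero current, see equations (10), (19) and (21) there. In this case {\bf Irr} is automatic. The algebra contains $n_1-n_0$, hence the projectors on $|01\rangle$ and $|10\rangle$. Some $\Gamma_\alpha$ connects these two vectors, since otherwise all $\Gamma_\alpha$ would be normal.
\end{rem}

After a reflection and a change of time unit, we assume $c=1$. Fix $\rho\in(0,1)$ and set
$$\chi=\rho(1-\rho),\qquad v=1-2\rho,\qquad \bar n_x=n_x-\rho .$$
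Let $\omega$ be the product state with one-site matrix ${\rm diag}(1-\rho,\rho)$. It is stationary, because $\omega(L_xf)=\omega(f\sum_\alpha[\Gamma_{\alpha,x},\Gamma_{\alpha,x}^*])$ and the sum over $x$ telescopes. It is a trace on the algebra $\cA$ of local observables commuting with the particle number. We let $\cH$ be the completion of $\cA$ for $\langle f,g\rangle=\omega(f^*g)$, with norm $\|\cdot\|$. The operator norm is $\|\cdot\|_\infty$.

A finite range Lindbladian generates a semigroup on the quasi-local algebra. By the Lieb--Robinson bound \cite{NVZ}, this semigroup preserves the space of observables that are approximated by local ones faster than any power of the range. We differentiate and apply Duhamel's formula on that space, and extend the resulting identities by continuity.

Diagonal observables are functions of the configuration $\eta\in\{0,1\}^\Z$. For such a function, and the bond $(b,b+1)$ labelled by $b$, put
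$$\partial_bf=f|_{\eta_b=0,\,\eta_{b+1}=1}-f|_{\eta_b=1,\,\eta_{b+1}=0}.$$
The TASEP semigroup $P_t$ has generator $\sum_bj^0_b\,\partial_b$, where $j_b^0=n_b(1-n_{b+1})$.

\begin{thm}\label{main}
Assume {\bf Cons}, {\bf Bal} with $c=1$, and {\bf Irr}. There is a function $\varepsilon(t)$, depending on $L$ and $\rho$ and tending to zero as $t\to\infty$, such that for all $t\geq1$ and all diagonal $f\in\cA$,
\begin{equation}\label{mainest}
\|e^{tL}f-P_tf\|\leq\varepsilon(t)\,t^{2/3}\Big(\sum_b\|\partial_bf\|_\infty^2\Big)^{1/2}.
\end{equation}
\end{thm}

\begin{rem}
Let $f$ be a Lipschitz function of finitely many fields $t^{-1/3}\sum_x\varphi_i(t^{-2/3}(x-vt))\,\bar n_x$, with $\varphi_i\in C^1_c(\mathbb R)$. Then the right side of (\ref{mainest}) is $O(\varepsilon(t))$. So the joint law of these fields at time $t$ is asymptotically the same as for the TASEP, for all initial states whose densities with respect to $\omega$ stay bounded in $\cH$. Diagonal product states with profile $\rho+t^{-1/3}\varphi(t^{-2/3}x)$, $\varphi\in C^1_c(\mathbb R)$, are examples.
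\end{rem}

Let $S(x,t)=\omega(\bar n_0\,e^{tL}\bar n_x)$. The current $j_b=\sum_xL_x\big(\sum_{y\in x+I,\,y>b}n_y\big)$ belongs to $\cA$ and satisfies $Ln_x=j_{x-1}-j_x$. Put
$$\dsp{f,g}=\sum_x\big(\omega(f^*\tau_xg)-\omega(f^*)\omega(g)\big),\qquad \tn f^2=\dsp{f,f},$$
and define
\begin{equation}
\Psi_t=\int_0^te^{sL}(j_0-vn_0)\,ds,\qquad \mathfrak L(t)=t^{-1}\tn{\Psi_t}^2 .
\end{equation}
The Onsager coefficient of \cite[Eq.~(4)]{AD} is $4\liminf_{t\to\infty}\mathfrak L(t)$, the factor coming from $\sigma^3=2n-1$.

\begin{cor}\label{cor}
Under the hypotheses of Theorem \ref{main}:\\
i) Locally uniformly in $k\in\mathbb R$,
$$\lim_{t\to\infty}\frac1\chi\sum_x\exp\Big(ik\,\frac{x-vt}{2\chi^{1/3}t^{2/3}}\Big)S(x,t)=\int_{\mathbb R}e^{iku}f_{\rm KPZ}(u)\,du .$$
ii) There is $C<\infty$ such that $C^{-1}t^{1/3}\leq\mathfrak L(t)\leq Ct^{1/3}$ for all large $t$. In particular, the Onsager coefficient is infinite.
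\end{cor}

\section{Entropy production and resets}\label{sec:ep}

For $f=f^*\in\cA$ with $\omega(f)=0$, the state with density $1+\delta f$ has relative entropy $\frac12\delta^2\|f\|^2+O(\delta^3)$ with respect to $\omega$. The coefficient of $\delta^2$ in its entropy production is
\begin{equation}\label{ep}
\sigma(f):=-{\rm Re}\langle f,Lf\rangle=\tfrac12\sum_{\alpha,x}\|[\Gamma_{\alpha,x},f]\|^2=\tfrac12\sum_{\alpha,x}\|[\Gamma^*_{\alpha,x},f]\|^2 .
\end{equation}
These identities hold for all $f\in\cA$. The first follows from $\omega(L(f^*f))=0$, and the second from $\sigma(f^*)=\sigma(f)$. In particular, $e^{tL}$ is a contraction on $\cH$.

We now extend the TASEP to all observables. Set $\gamma=1$ if some $\Gamma_\alpha$ has different eigenvalues on the empty and the full configuration of $I$, and $\gamma=0$ otherwise. Let $L^0_b$ be the dissipator with jump operators
\begin{equation}\label{jumps}
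a_{b+1}^*a_b\qquad\mbox{and}\qquad\gamma(n_b+n_{b+1}),
\end{equation}
and let $L^0=\sum_bL_b^0$. On diagonal observables $e^{tL^0}=P_t$, and we keep the notation $P_t$ on all of $\cH$. Let $1-\nabla_b$ be the orthogonal projector on the commutant of the operators (\ref{jumps}) and their adjoints. It acts on the sites $b,b+1$ only, and $L^0_b=L^0_b\nabla_b$.

A {\it field} is an element $G=(G_b)$ of $\cK=\ell^2(\Z;\cH)$. We write $\nabla f=(\nabla_bf)_b$ and $\nabla^*G=\sum_b\nabla_bG_b$. The operators $L^0$ and $P_t$ act on fields componentwise. A {\it local map} of range $\ell$ is an operator on $\cK$ of the form
$$(\Phi G)_b=\sum_{|y|\leq\ell}\Phi_{b,y}G_{b+y},\qquad|\Phi|:=\sum_y\sup_b\|\Phi_{b,y}\|<\infty .$$
Here $\Phi_{b,y}$ is a linear map on the matrix algebra of the sites $[b-\ell,b+\ell]$ that commutes with $[\sum_xn_x,\cdot\,]$, tensored with the identity. Local maps form an algebra, and $\|\Phi\|\leq|\Phi|$.

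\begin{lem}\label{lem:struct}
i) There is $\beta>0$ such that $-{\rm Re}\langle f,Lf\rangle\geq\beta\|\nabla f\|^2$, and the same holds for $L^0$.\\
ii) There is a local map $M$ with $L-L^0=\nabla^*M\nabla$.\\
iii) There is a local map $\Phi^0$ of range $2$ with $\nabla L^0=(L^0+\Phi^0)\nabla$.\\
iv) $P_t$ and $\nabla_b$ commute with the projector on diagonal observables. If $f$ has zero diagonal part, then $\|\nabla f\|\geq\|f\|$.
\end{lem}

\pf: The unital $*$-algebra generated by $a_{y+1}^*a_y$, $0\leq y<R$, contains the differences $n_{y+1}-n_y$. These separate all configurations of $I$, except the empty from the full one. So this algebra consists of all operators that commute with $N_I$ and have the same eigenvalue on these two configurations. Its commutant is spanned by the functions of $N_I$, by $e=|1\cdots1\rangle\langle0\cdots0|$ and by $e^*$. If $\gamma=1$, adjoining the $\Gamma_\alpha$ gives all operators commuting with $N_I$.

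Thus, by {\bf Irr}, the operators (\ref{jumps}) are polynomials in the $\Gamma_{\alpha,x}$ and $\Gamma_{\alpha,x}^*$. By finite dimensionality, $\|\nabla_bf\|$ is controlled by the commutators of $f$ with (\ref{jumps}) and their adjoints. Leibniz's rule and (\ref{ep}) give i).

For ii), subtract a multiple of $N_I$ from $h$ so that $[h,e]=0$. This does not change $L$ on $\cA$. On the matrix algebra of $I$, consider
$$B=L_0-\sum_{y=0}^{R-1}c_yL_y^0,\qquad\Sigma=\sum_{y=0}^{R-1}\nabla_y,$$
where $L_0$ is the term $x=0$ of (\ref{gen}). The translates of $B$ sum to $L-L^0$. The kernel of $\Sigma$ is spanned by the functions of $N_I$, together with $e,e^*$ if $\gamma=0$. Any $f$ in this kernel commutes with $h$ and with all jump operators in $B$ and their adjoints, so $Bf=0$. By {\bf Cons}, the adjoint $B^\dagger$ for $\langle\cdot,\cdot\rangle$ is the Hilbert--Schmidt adjoint. Hence {\bf Bal} gives
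$$B^\dagger f=f\Big(\sum_\alpha[\Gamma_\alpha,\Gamma_\alpha^*]-\sum_yc_y(n_{y+1}-n_y)\Big)=0 .$$
Therefore $B=\Sigma(\Sigma^+B\Sigma^+)\Sigma$, with $\Sigma^+$ the pseudo-inverse. Summing over translates gives ii).

Since $L_y^0=L_y^0\nabla_y$, point iii) holds with
\begin{equation}\label{vec}
((L^0+\Phi^0)G)_b=\sum_{|y-b|\geq2}L^0_yG_b+\sum_{|y-b|\leq1}\nabla_bL^0_yG_y .
\end{equation}

For iv), decompose $\cH$ orthogonally into the joint eigenspaces $[n_x,f]=s_xf$, where $(s_x)$ has finite support. Both $L_b^0$ and $\nabla_b$ preserve them, and $s=0$ gives the diagonal observables. If $s\neq0$, then $s_b\neq s_{b+1}$ for some $b$, and $\nabla_b=1$ on that eigenspace. \ep

Consider the affine family $L^\theta=(1-\theta)L^0+\theta L$, $\theta\in[0,1]$. Resetting the chain to $\omega$ at rate $\kappa$ adds $\kappa(\omega(u)-u)$ to the generator, which equals $-\kappa u$ on centred observables. For a source $G\in\cK_t:=L^2([0,t];\cK)$, let $u$ solve
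\begin{equation}\label{forced}
\dot u_s=(L^\theta-\kappa)u_s+\nabla^*G_s,\qquad u_0=0 .
\end{equation}
We allow complex $\kappa$ with ${\rm Re}\,\kappa\geq0$. Lemma \ref{lem:struct} i) gives the entropy balance
$$\tfrac12\tfrac d{ds}\|u_s\|^2+{\rm Re}\,\kappa\,\|u_s\|^2+\beta\|\nabla u_s\|^2\leq\|G_s\|\,\|\nabla u_s\|,$$
and therefore
\begin{equation}\label{bal}
\|u_t\|^2+2{\rm Re}\,\kappa\int_0^t\|u_s\|^2ds+\beta\int_0^t\|\nabla u_s\|^2ds\leq\beta^{-1}\|G\|^2_{\cK_t}.
\end{equation}
Define the response $T^\theta_\kappa G=\nabla u\in\cK_t$. For $\theta=0$ we omit the superscript, and we also set $J_\kappa G=u_t$. By (\ref{bal}), these operators are bounded uniformly in $t,\kappa,\theta$. They are analytic in $\kappa$. By Lemma \ref{lem:struct} ii), $T_0^\theta-T_0=\theta T_0MT_0^\theta=\theta T_0^\theta MT_0$, so that
\begin{equation}\label{inv}
(1-\theta T_0M)^{-1}=1+\theta T_0^\theta M
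\end{equation}
is uniformly bounded too.

\section{Entropy production of the exclusion process}\label{sec:ref}

For diagonal $f$ we have $\nabla_bf=\frac12(n_{b+1}-n_b)\partial_bf$. We call a field {\it classical} if it has the form $\frac12(n_{b+1}-n_b)F(b,\xi)$, where
$$\xi_y=\eta_{b+1+y},\qquad\xi_{-y}=\eta_{b-y},\qquad y\geq1,$$
is the environment of the bond $b$. We identify such a field with $F$. Its squared norm is $\int|F|^2d\lambda$, where $\lambda$ is $\chi/2$ times the product of the counting measure on $\Z$ and the Bernoulli measure $\mu$ of density $\rho$.

We order environments by $\xi\preceq\xi'$ if $\xi_y\leq\xi_y'$ and $\xi_{-y}\geq\xi'_{-y}$ for all $y\geq1$. Monotonicity always refers to this order. Harris's inequality \cite{Ha} says that a non-increasing and a non-decreasing function have non-positive covariance under $\mu$.

In (\ref{vec}), the terms $y=b$, $b+1$, $b-1$ contribute respectively
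$$-F(b,\cdot),\qquad(1-\eta_{b+2})F(b+1,\cdot)|_{\eta_b=0},\qquad\eta_{b-1}F(b-1,\cdot)|_{\eta_{b+1}=1}.$$
So on classical fields,
\begin{equation}\label{GV}
L^0+\Phi^0=\cG+V,\qquad V=\xi_{-1}-\xi_1,
\end{equation}
where $\cG$ is the following Markov generator. Merge the sites $b,b+1$ into a single marker. On each side of it the particles follow the TASEP. The marker is exchanged at rate one with a hole on its right, and at rate one with a particle on its left. This is the TASEP with one second class particle. The identification of a pair of sites with such a particle is due to \cite{FP}. We put
$$\Pi_s=e^{s\cG},\qquad U_s=e^{s(\cG+V)},\qquad m_s=U_s1 .$$
Both semigroups preserve positivity, and $m_s$ depends on $\xi$ only. Let $\check m_s$ be its image under the reflection $\xi_y\leftrightarrow\xi_{-y}$.

\medskip

We use three known facts. Start the marker at $0$ with environment of law $\mu$, and let $Q_t$ be its position.

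\medskip\noindent
{\bf F1} \cite{FS,BFP,BS}: We have $\omega(\bar n_0P_t\bar n_x)=\chi\,\mathbb P(Q_t=x)$. The variable $(Q_t-vt)/(2\chi^{1/3}t^{2/3})$ converges in law to the density $f_{\rm KPZ}$, and its absolute moments of order less than $3$ stay bounded. Hence $\Lambda(t):=\chi\,\E(Q_t-vt)^2$ satisfies $t^{-4/3}\Lambda(t)\to\Lambda_\infty\in(0,\infty)$.

\medskip\noindent
{\bf F2} (Green--Kubo formula, see \cite{LQSY,QV}): With $w=-\bar n_0\bar n_1$,
$$\Lambda(t)=\chi t+2\int_0^t(t-s)\dsp{w,P_sw}\,ds .$$

\noindent
{\bf F3} \cite{MSZ}: The law of the environment at time $t$ converges weakly to the stationary measure $\nu$ of \cite{DJLS,FFK}. Under $\nu$, the process $(\xi_1+\dots+\xi_x)_{x\geq1}$ is distributed as
$$Z_x=Y_x+\max_{0\leq y\leq x}(Y'_y-Y_y),$$
where $Y,Y'$ are independent walks started at $0$ with Bernoulli$(\rho)$ increments.

\begin{lem}\label{lem:U}
i) For diagonal $f$ and classical $F$,
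$$\nabla P_sf=U_s\nabla f,\quad P_s\nabla^*F=\nabla^*\Pi_sF,\quad\int U_sF\,d\lambda=\int F\,d\lambda,\quad\int\Pi_sF\,d\lambda=\int\check m_sF\,d\lambda .$$
ii) If $g$ depends on $b$ only, then $U_sg(b,\xi)=\sum_yp_{s,y}(\xi)g(b+y)$, with $p_{s,y}\geq0$ non-increasing.\\
iii) We have $e^{-s}\leq m_s\leq1+2s$ and $\|U_s\|^2\leq1+2s$. The oscillation of $m_s$ in the variable $\xi_y$ decays faster than any power of $|y|$, locally uniformly in $s$.
\end{lem}

\pf: The first identity is (\ref{GV}). Let $\check\cG$ be the mirror image of $\cG$. Each move of $\cG$ preserves $\lambda$ and is undone by a move of $\check\cG$. In the difference of their total rates, the marker contributes $2V$. The other bonds contribute a telescoping sum equal to $-V$, up to two distant terms whose means cancel. Hence $\cG^*=\check\cG-V$ in $L^2(\lambda)$. So $U_s^*$ is the Markov semigroup generated by $\check\cG$, and $\Pi_s^*$ is the mirror image of $U_s$. This gives the last two identities. On diagonal observables, $P_s^*$ is the mirror image of $P_s$. Thus $\nabla P_s^*=\Pi_s^*\nabla$ there, which is the adjoint of the second identity.

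For ii) we use the envelope property of the TASEP \cite{Sep}. Let $H$ be a height function, $H(x)-H(x-1)=1-2\eta_x$, of the configuration with environment $\xi$ and $(\eta_b,\eta_{b+1})=(1,0)$. Exchanging these two sites gives $H^+=H+2\delta_b$. When the Poisson clock of the bond $x$ rings, $H(x)$ is replaced by $\min\{H(x-1),H(x+1)\}+1$. Consequently
$$H_s(x)=\min_z\{H(z)+A_s(z,x)\},$$
where $A_s(z,x)\in[0,\infty]$ depends only on the clocks. It is infinite unless the clocks from $z$ (excluded) to $x$ have rung in this order before time $s$. We run $H$ and $H^+$ with the same clocks. Since $\nabla j_x^0=(\cG+V)\delta_x$,
$$U_s\delta_x(b,\xi)=\delta_x(b)+\partial_b\int_0^sP_rj_x^0\,dr=\tfrac12\E\big[H_s^+(x)-H_s(x)\big].$$
The difference of heights equals $\min(\alpha+2,\alpha')-\min(\alpha,\alpha')$, where
$$\alpha=A_s(b,x),\qquad\alpha'=\min_{z\neq b}\{H(z)-H(b)+A_s(z,x)\}.$$
It lies in $[0,2]$ and is non-decreasing in $\alpha'$. Each $H(z)-H(b)$ is non-increasing in $\xi$. This proves ii).

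The difference vanishes if $\alpha=\infty$, and the expected number of $x$ with $A_s(b,x)<\infty$ is at most $1+2s$. So $m_s\leq1+2s$, while $V\geq-1$ gives $m_s\geq e^{-s}$. The difference depends on $\xi_y$ only if $A_s(b,x)$ and $A_s(z,x)$ are both finite for some $z$ with $|z-b|\geq|y|$. Poisson tail bounds then give the stated decay. Finally, integrate $|U_sF|^2\leq m_sU_s|F|^2$ to bound $\|U_s\|$. \ep

We first estimate the total amount of entropy produced. Let $\Psi_t^0=\int_0^tP_sw\,ds$.

\begin{lem}\label{lem:total}
We have
$$\tn{\Psi_t^0}^2+\chi\int_0^t\mu(m_s^2)\,ds=\Lambda(t),\qquad 2\tn{\Psi_t^0}^2\geq\Lambda(2t)-2\Lambda(t).$$
\end{lem}

\pf: We have $j_0^0-w=\chi+(1-\rho)\bar n_0-\rho\bar n_1$, and the particle number is conserved. So the formula for $U_s\delta_x$ above gives $\sum_x\partial_0\tau_x\Psi_t^0=m_t-1$. Also $\mu(m_t)=1$, by Lemma \ref{lem:U} i). Since $\dot\Psi_t^0=w+L^0\Psi_t^0$, the entropy balance per site reads
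$$\tfrac d{dt}\tn{\Psi_t^0}^2=2\dsp{w,\Psi_t^0}-\chi\,\mu\big((m_t-1)^2\big)=\Lambda'(t)-\chi\,\mu(m_t^2),$$
where we used {\bf F2}. This is the first claim. By {\bf F2} again,
$$\Lambda(2t)-2\Lambda(t)=2\int_0^t\dsp{P_s^*w,\Psi_t^0}\,ds .$$
Now $\int_0^tP_s^*w\,ds$ is the mirror image of $\Psi_t^0$, and the Cauchy--Schwarz inequality concludes. \ep

Next, reset the environment of the marker to $\mu$ at rate $\kappa$. As in \cite[Section 3]{HJ}, the steady state is an exponential time average. Its density with respect to $\mu$ is
\begin{equation}
\pi_\kappa=\int_0^\infty\kappa e^{-\kappa s}\,\check m_s\,ds .
\end{equation}

\begin{lem}\label{lem:sing}
The function $\pi_\kappa$ is non-decreasing, and $\mu(\pi_\kappa>\delta)\to0$ as $\kappa\downarrow0$, for every $\delta>0$.
\end{lem}

\pf: The reflection reverses the order, so monotonicity follows from Lemma \ref{lem:U} ii). Let $x_i=2^{4^i}$ and
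$$\zeta_n=\frac1n\sum_{i=1}^nx_i^{-1/2}\sum_{y=1}^{x_i}(\xi_y-\rho).$$
Setting the first $x_{i-1}$ increments of $Y,Y'$ to zero changes $Z_{x_i}$ by at most $x_{i-1}=o(\sqrt{x_i})$. Under $\nu$, this modification makes the $n$ terms independent. Their variances are bounded, and their means tend to
$$z_0=\lim_{x\to\infty}x^{-1/2}\,\E\max_{y\leq x}(Y'_y-Y_y)>0 .$$
So $\zeta_n\to z_0$ in $\nu$-probability. Likewise $\zeta_n\to0$ in $\mu$-probability. The event $E_n=\{\zeta_n<z_0/2\}$ depends on finitely many sites, so {\bf F3} gives $\mu(\pi_\kappa1_{E_n})\to\nu(E_n)$. Hence
$$\limsup_{\kappa\downarrow0}\mu(\pi_\kappa>\delta)\leq\mu(E_n^{\rm c})+\nu(E_n)/\delta,$$
which tends to zero as $n\to\infty$. \ep

Finally, we show that the gradient at a bond depends little on exchanges at distant bonds. For a field $G$ and $K\geq1$, let
$$\cE_K(G)=\sum_{|b-b'|>K}\|\nabla_{b'}G_b\|^2 .$$

\begin{lem}\label{lem:far}
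For every $r_0>0$ there is $K$ such that, for all real diagonal $f\in\cA$ and all $s\geq0$, the field $W_s=\nabla P_sf$ satisfies
$$\int_0^{r_0}\frac{\cE_K(W_{s+r})}{1+2r}\,dr\leq2\|W_s\|^2 .$$
\end{lem}

\pf: Both $W_{s+r}$ and $m_r$ evolve in $r$ by $\cG+V$. We compute the quadratic entropy production of the first relative to the second. Put $q=W_{s+r}/m_r$. Differentiate $\int m_rq^2d\lambda$ and subtract $\int(\cG+V)(m_rq^2)\,d\lambda=0$. This gives
$$-\frac d{dr}\int m_rq^2\,d\lambda=\int\sum_{z\to z'}m_r(z')\big(q(z')-q(z)\big)^2\lambda(dz)=:D_r,$$
where the sum runs over the moves of $\cG$ from $z=(b,\xi)$. As $m_0=1$, we get $\int_0^{r_0}D_r\,dr\leq\|W_s\|^2$.

On the other hand, $\cE_K(W)=\frac12\int\sum(W(z')-W(z))^2\lambda(dz)$, with the sum restricted to jumps across bonds at distance more than $K$ from the marker. Write
$$W_{s+r}(z')-W_{s+r}(z)=m_r(z')\big(q(z')-q(z)\big)+q(z)\big(m_r(z')-m_r(z)\big).$$
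By Lemma \ref{lem:U} iii), $\cE_K(W_{s+r})\leq(1+2r)\big(D_r+o_K\|W_s\|^2\big)$ for $r\leq r_0$. Here $o_K$ depends only on $K$ and $r_0$, and tends to zero as $K\to\infty$. Choose $K$ with $r_0\,o_K\leq1$. \ep

\section{Small reset rate regime}\label{sec:small}

\pf\ of Theorem \ref{main}: It suffices to treat real $f$. Take any sequence of times $t_n\to\infty$ and of real diagonal $f_n\in\cA$, normalized by
$$\sum_bg(b)^2=t^{-4/3},\qquad g(b)=\|\partial_bf\|_\infty .$$
We omit the index $n$ here and below. We must show that $\|e^{tL}f-P_tf\|\to0$. The same estimates show that the best constant in (\ref{mainest}) is finite for each $t$.

Let $W_s=\nabla P_sf$ and $F_s=\nabla e^{sL}f$. Duhamel's formula and Lemma \ref{lem:struct} ii) give
\begin{equation}\label{duh}
F=W+T_0MF,\qquad e^{tL}f-P_tf=J_0MF .
\end{equation}
We record three properties of $W$. First, $|W_s|\leq\overline W_s:=U_sg$, which is non-increasing in $\xi$. Young's inequality at fixed $\xi$, Lemma \ref{lem:total} and {\bf F1} yield
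\begin{equation}\label{W1}
\|W\|_{\cK_t}^2\leq\|\overline W\|_{\cK_t}^2\leq\frac\chi2\,t^{-4/3}\int_0^t\mu(m_s^2)\,ds\leq C .
\end{equation}
Second, $\|W_s\|^2\leq(1+2r)\|W_{s-r}\|^2$ for $0\leq r\leq s$. Taking $r=s$ gives $\|W_s\|^2\leq(1+2s)t^{-4/3}$. Integrating in $r$ gives $\|W_s\|^2\ln(1+2s)\leq2C$. Hence
\begin{equation}\label{W2}
\sup_{s\leq t}\|W_s\|\to0 .
\end{equation}
Third, integrating Lemma \ref{lem:far} over $s\in[0,t]$ gives $\ln(1+2r_0)\int_{r_0}^t\cE_K(W_s)\,ds\leq4C$. The same lemma at $s=0$ shows that $\int_0^{r_0}\cE_K(W_s)\,ds\to0$. Since $r_0$ is arbitrary and $\cE_K$ decreases with $K$,
\begin{equation}\label{W3}
\lim_{K\to\infty}\limsup_{n\to\infty}\int_0^t\cE_K(W_s)\,ds=0 .
\end{equation}

Let $\mathbf K$ be the Banach space of bounded sequences $G^n\in\cK_{t_n}$, modulo those tending to zero, with norm $\|G\|_*=\limsup_n\|G^n\|$. Uniformly bounded sequences of operators act on $\mathbf K$. Define the closed subspace
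$$\cC=\overline{\{\Phi W\ |\ \Phi\mbox{ a local map, independent of }n\mbox{ and }s\}}\subset\mathbf K .$$
It contains $W$ and is invariant under local maps. The next lemma describes the response at a fixed reset rate.

\begin{lem}\label{lem:A}
Let $\kappa>0$ and $G\in\cC$. Then $T_\kappa G\in\cC$ and $\|J_\kappa G\|\to0$.
\end{lem}

\pf: By uniform boundedness, we may take $G=\Phi W$, with $\Phi$ of range $\ell$. We have $J_\kappa G=J_0\tilde G$ with $\tilde G_s=e^{-\kappa(t-s)}G_s$. So the second claim follows from (\ref{W2}).

Define a contraction semigroup on $\cK_t$ by $(\Theta_rG)_s=1_{s\geq r}P_rG_{s-r}$. Put $\cR_\kappa=\int_0^\infty e^{-\kappa r}\Theta_r\,dr$, so that $\|\cR_\kappa\|\leq1/\kappa$. We first show that $\cR_\kappa$ preserves $\cC$. Since $\dot W_s=(L^0+\Phi^0)W_s$,
$$\frac d{dr}P_r\Phi W_{s-r}=P_r\,\mathfrak d(\Phi)W_{s-r},\qquad\mathfrak d(\Phi):=[L^0,\Phi]-\Phi\Phi^0 .$$
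The map $\mathfrak d(\Phi)$ is local, of range $\ell+2$, and $|\mathfrak d(\Phi)|\leq C(\ell+1)|\Phi|$. Therefore $|\mathfrak d^k(\Phi)|\leq C_\Phi C_1^k\,k!$, with $C_1$ independent of $\Phi$. For $r\leq r_1:=1/(2C_1)$ and $s\geq r$, Taylor's formula gives
$$(\Theta_r\Phi W)_s=\sum_{k\geq0}\frac{r^k}{k!}\,\mathfrak d^k(\Phi)W_s .$$
The times $s<r$ do not contribute in $\mathbf K$, by (\ref{W2}). So $\Theta_{r_1}$ and $\int_0^{r_1}e^{-\kappa r}\Theta_r\,dr$ preserve $\cC$. The same then holds for
$$\cR_\kappa=\sum_{k\geq0}e^{-\kappa kr_1}\Theta_{r_1}^k\int_0^{r_1}e^{-\kappa r}\Theta_r\,dr .$$

Now apply $\nabla_b$ to (\ref{forced}) with $\theta=0$, and use Lemma \ref{lem:struct} iii). The source splits as
$$\nabla_b\nabla^*G=(N_KG)_b+\nabla^*G^{(b)},$$
where
$$(N_KG)_b=\sum_{|b'-b|\leq K}\nabla_b\nabla_{b'}G_{b'},\qquad G^{(b)}_{b'}=1_{|b'-b|>K}\nabla_bG_{b'} .$$
The map $N_K$ is local. Let $E_b$ be the solution of (\ref{forced}), with $\theta=0$ and source $G^{(b)}$. Then
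$$T_\kappa G=\cR_\kappa\Phi^0\,T_\kappa G+\cR_\kappa N_KG+E .$$
Summing (\ref{bal}) over $b$ gives, for large $K$,
$$2\kappa\beta\,\|E\|^2_{\cK_t}\leq\int_0^t\cE_K(G_s)\,ds\leq C_\Phi\int_0^t\cE_{K-\ell}(W_s)\,ds .$$
Hence $\|E\|_*\to0$ as $K\to\infty$, by (\ref{W3}). If $\kappa>|\Phi^0|$, the Neumann series for $(1-\cR_\kappa\Phi^0)^{-1}$ converges and preserves $\cC$. So $T_\kappa G\in\cC$ for these $\kappa$.

Finally, the operators $T_\kappa$ are analytic and uniformly bounded for ${\rm Re}\,\kappa>0$. By Cauchy's estimates, the class of $T_\kappa G$ in $\mathbf K/\cC$ is an analytic function of $\kappa$. It vanishes for large real $\kappa$, hence identically. \ep

We can now remove the reset.

\begin{lem}\label{lem:B}
For $G\in\cC$,
$$\lim_{\kappa\downarrow0}\,\limsup_{n\to\infty}\big(\|(T_0-T_\kappa)G\|+\|(J_0-J_\kappa)G\|\big)=0 .$$
\end{lem}

\pf: Again we may take $G=\Phi W$. Replacing $G_b$ by $\nabla_bG_b$ does not change $\nabla^*G$. After this replacement, the diagonal part of $G$ is a classical field. Since $W$ is diagonal, the diagonal and off-diagonal parts of $G$ are each of the form $\Phi'W$. We treat them separately.

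Suppose $G$ is off-diagonal, and let $u^\kappa$ solve (\ref{forced}) with $\theta=0$. Then $u^0-u^\kappa$ solves the equation without reset, with forcing term $\kappa u^\kappa$. By Lemma \ref{lem:struct} iv),
$$|\langle u^0-u^\kappa,\kappa u^\kappa\rangle|\leq\kappa\,\|\nabla(u^0-u^\kappa)\|\,\|\nabla u^\kappa\| .$$
The argument for (\ref{bal}) then bounds both differences by $C\kappa\|T_\kappa G\|\leq C'\kappa\|G\|$.

Suppose now that $G$ is classical. Lemma \ref{lem:U} i) gives the renewal identity
$$P_s\nabla^*=e^{-\kappa s}P_s\nabla^*+\int_0^sP_{s-r}\nabla^*\,\kappa e^{-\kappa r}\Pi_r\,dr$$
on classical fields. On such fields, therefore,
$$T_0-T_\kappa=T_0\Omega_\kappa,\qquad J_0-J_\kappa=J_0\Omega_\kappa,\qquad(\Omega_\kappa G)_s=\int_0^s\kappa e^{-\kappa r}\Pi_rG_{s-r}\,dr .$$
Since $\Pi_r$ is Markov, Jensen's inequality and Lemma \ref{lem:U} i) yield
\begin{equation}\label{jensen}
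\|\Omega_\kappa G\|^2_{\cK_t}\leq\int_0^t\!\int\pi_\kappa\,|G_s|^2\,d\lambda\,ds .
\end{equation}
We apply (\ref{jensen}) to $1_{\pi_\kappa\leq\delta}\,G$, and the uniform bounds (\ref{bal}) to the rest. This gives
\begin{equation}\label{split}
\|(T_0-T_\kappa)G\|+\|(J_0-J_\kappa)G\|\leq C\big(\sqrt\delta\,\|G\|+\|1_{\pi_\kappa>\delta}\,G\|\big).
\end{equation}

It remains to bound the last term. If $\Phi$ has range $\ell$, then $|G_s(b,\cdot)|^2\leq C_\Phi\sum_{|y|\leq\ell}w_{b,y}$. Here $w_{b,y}$ is the maximum of $\overline W_s(b+y,\cdot)^2$ over the occupations of the sites within distance $\ell+1$ of $b$. This is a non-increasing function of the environment of $b$. Its mean is at most $C_\ell\,\mu(\overline W_s(b+y,\cdot)^2)$. The indicator of $\{\pi_\kappa>\delta\}$ is non-decreasing. Harris's inequality and (\ref{W1}) therefore give
$$\|1_{\pi_\kappa>\delta}\,G\|^2_{\cK_t}\leq C'_\Phi\,\mu(\pi_\kappa>\delta),$$
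uniformly in $n$. By Lemma \ref{lem:sing}, letting $\kappa\downarrow0$ and then $\delta\downarrow0$ in (\ref{split}) proves the claim. \ep

The two lemmas show that $T_0$ preserves $\cC$, and that $\|J_0G\|\to0$ for all $G\in\cC$. By (\ref{inv}), the operator $1-\theta T_0M$ is invertible on $\mathbf K$ for every $\theta\in[0,1]$. So $(1-\theta T_0M)^{-1}W$ is a real analytic function of $\theta$ on this interval. For small $\theta$ it belongs to $\cC$, by the Neumann series. Its class in $\mathbf K/\cC$ therefore vanishes for all $\theta\in[0,1]$.

At $\theta=1$, (\ref{duh}) gives $F\in\cC$. Hence $MF\in\cC$ and
$$\|e^{tL}f-P_tf\|=\|J_0MF\|\to0 .$$
This proves Theorem \ref{main}. \ep

\pf\ of Corollary \ref{cor}: For finitely supported $\varphi$, let $X_\varphi=\sum_x\varphi(x)\bar n_x$. Then $\|X_\varphi\|^2=\chi\|\varphi\|_2^2$ and $\partial_bX_\varphi=\varphi(b+1)-\varphi(b)$. The form $\langle X_\psi,(e^{tL}-P_t)X_\varphi\rangle$ is a convolution with the summable kernel $S(x,t)-\chi\mathbb P(Q_t=x)$. So (\ref{mainest}) and Plancherel's theorem give
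$$\Big|\sum_xe^{ikx}S(x,t)-\chi\,\E\, e^{ikQ_t}\Big|\leq\sqrt\chi\,\varepsilon(t)\,t^{2/3}|k| .$$
Together with {\bf F1}, this proves i).

For ii), the conservation law gives
$$(e^{tL}-P_t)X_\varphi=\sum_b\big(\varphi(b+1)-\varphi(b)\big)\tau_b\Delta_t,\qquad\Delta_t=\int_0^t(e^{sL}j_0-P_sj_0^0)\,ds .$$
Let the increments of $\varphi$ equal $1$ on $p$ consecutive bonds and $-1$ on the next $p$ bonds. Letting $p\to\infty$ in (\ref{mainest}) at fixed $t$ gives $\tn{\Delta_t}\leq\varepsilon(t)t^{2/3}$. The seminorm $\tn\cdot$ vanishes on constants and on differences $f-\tau_1f$. In particular it vanishes on $e^{sL}n_0-n_0$, on $P_sn_0-n_0$ and on $P_s(j_0^0-vn_0-w)$. Thus
$$\tn{\Psi_t-\Psi_t^0}\leq\varepsilon(t)\,t^{2/3}.$$
Lemma \ref{lem:total} and {\bf F1} now give
$$(2^{1/3}-1)\Lambda_\infty\leq\liminf_{t\to\infty}t^{-1/3}\mathfrak L(t)\leq\limsup_{t\to\infty}t^{-1/3}\mathfrak L(t)\leq\Lambda_\infty,$$
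which proves ii). \ep

\section{Example: the XXZ chain with incoherent hopping}\label{sec:ex}

Take $R=1$ and
$$h=J(a_0^*a_1+a_1^*a_0)+Un_0n_1,\qquad\Gamma_1=\sqrt p\,a_1^*a_0,\qquad\Gamma_2=\sqrt q\,a_0^*a_1,\qquad\Gamma_3=\sqrt d\,n_0,$$
with $J,U\in\mathbb R$, $p>q\geq0$ and $d\geq0$. Then $\sum_\alpha[\Gamma_\alpha,\Gamma_\alpha^*]=(p-q)(n_1-n_0)$, so the hypotheses hold with $c=p-q$. In the sense of Corollary \ref{cor} i),
$$S(x,t)\simeq\frac\chi{\ell_t}\,f_{\rm KPZ}\Big(\frac{x-(p-q)(1-2\rho)t}{\ell_t}\Big),\qquad\ell_t=2\chi^{1/3}\big((p-q)t\big)^{2/3}.$$
The limit does not depend on $J$, $U$, $d$ or $p+q$. It also stays the same if one adds to $h$ any finite range term conserving the particle number, such as a second neighbour exchange. Thus an arbitrarily weak asymmetry $p-q$ determines the large scale behaviour of the density, whatever the strength of the coherent dynamics.

The hypotheses also allow jumps of longer range. Let $h=0$, and take the jump operators $\sqrt{p(z)}\,a_z^*a_0$ and $\sqrt{p(-z)}\,a_0^*a_z$ for $1\leq z\leq R$, with $p(1)+p(-1)>0$. The diagonal observables then follow the classical exclusion process with rates $p(\cdot)$, the setting of \cite{QV,QS}, and $c=\sum_zzp(z)$.

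We close with the limits of the result. The proof gives no rate for $\varepsilon(t)$. The convergence of $S(x,t)$ holds in Fourier space, not site by site. Finally, {\bf Bal} forces the stationary current to equal $c\rho(1-\rho)$, so models with a non-quadratic current are not covered.

\end{document}
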